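\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\tP}{\tilde P}
\newcommand{\all}{\mathrm{all}}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title{On regular functions and canonical bases for non-commutative local systems}
\author{Claude}
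\date{Autonomous unpublished manuscript}

\keywords{Decorated local systems, non-commutative cluster algebras, canonical bases, free ideal rings}

\begin{abstract}
A.~Berenstein and V.~Retakh attached a non-commutative cluster algebra to a marked surface, and C.~Kineider and E.~Rogozinnikov realized its generators as coordinates of decorated $\GL_2(A)$-local systems. We determine the regular functions of this theory for all surfaces with marked points on the boundary. In every rank $n$, a non-commutative rational function of decorated $\GL_n(A)$-local systems that is regular on the charts of all triangulations is a polynomial in Wilson lines. For $n=2$ we prove two conjectures of Berenstein and Retakh: their algebra embeds in a free skew field, and its universally Laurent elements are the polynomials in arcs and inverse boundary arcs. We then establish a non-commutative form of the Fock--Goncharov duality. The universally Laurent elements have a canonical basis with non-negative structure constants, which contains all cluster monomials and is parametrized by the free group of any triangulation.
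\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The abelianization of local systems along spectral networks goes back to D.~Gaiotto, G.~W.~Moore and A.~Neitzke \cite{GMN}. It was extended to non-commutative coefficients by A.~Goncharov and M.~Kontsevich \cite{GK} and by C.~Kineider and E.~Rogozinnikov \cite{KR}. Given a triangulation of a surface $S$, it turns a transverse decorated $\GL_2(A)$-local system into an $A^\times$-local system on a two-fold covering $\Sigma$ of $S$. The resulting coordinates satisfy the relations of the non-commutative cluster algebra of A.~Berenstein and V.~Retakh \cite{BR}, as do the coordinates of symplectic representations in \cite{AGRW}.

For commutative coefficients, the Laurent phenomenon is only the beginning of the theory. The functions that are Laurent in all charts are polynomials in Wilson lines \cite{Mu,Sh,IOS}. The duality of V.~Fock and A.~Goncharov \cite{FG} provides them with a canonical basis, which has non-negative structure constants and is indexed by the lattice of any single chart; see \cite{MSW,Th,GHKK}. For non-commutative coefficients the Laurent phenomenon is known \cite{BR,KR,BHR}, but the next steps remained open even for polygons. Berenstein and Retakh conjectured that their algebra of a polygon embeds in a free skew field, and they conjectured a description of its universally Laurent elements \cite[Section~2]{BR}. The commutative proofs do not apply, because denominators cannot be cleared, and two crossing arcs in a product cannot be moved next to each other.

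The aim of this paper is to prove these conjectures, to extend them to higher rank, and to construct the canonical basis.

Let $S$ be a compact oriented surface with marked points, all of which lie on the boundary. Fix $n\geq2$. The decorated $\GL_n(A)$-local systems whose flags are transverse along the boundary form a functor of the $\Q$-algebra $A$. It is represented by an algebra $\OO_\partial$, which is generated by the entries of Wilson lines. Requiring that the three flags of every triangle of a triangulation $\T$ are in general position gives a localization $\OO_\T$ of $\OO_\partial$. This is the algebra of functions on the chart of $\T$ (see Section~\ref{sec:loc} for the definitions).

\begin{teo}\label{thm:A}
For every $n\geq 2$, the algebras $\OO_\partial$ and $\OO_\T$, for all triangulations $\T$, embed compatibly in one skew field. If $S$ is not a triangle, and if $\T_1$ and $\T_2$ have no common internal edge, then
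$$\OO_{\T_1}\cap\OO_{\T_2}=\bigcap_\T\OO_\T=\OO_\partial .$$
\end{teo}

Now let $n=2$. The algebra $\A_S$ of \cite{BR} has an invertible generator $x_\gamma$ for every non-trivial homotopy class $\gamma$ of oriented paths between marked points. The edges of a triangulation $\T$ generate a free group $T_\T\subset\A_S^\times$, and the group algebra $\Q T_\T\subset\A_S$ is the algebra of non-commutative Laurent polynomials of $\T$. We call \emph{monomial} any product of elements $x_\gamma$ and of inverses of boundary arcs, and we denote by $\U_S$ the span of the monomials. A \emph{cluster monomial} is a monomial all of whose arcs belong to one triangulation.

\begin{teo}\label{thm:B}
\begin{enumerate}
\item The algebra $\A_S$ embeds in the free skew field of fractions of $\Q T_\T$. In particular, it is a domain.
\item The algebra of universally Laurent elements $\bigcap_\T\Q T_\T$ is equal to $\U_S$.
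\item The triangle and exchange relations in which only boundary arcs are inverted are defining relations for $\U_S$.
\end{enumerate}
\end{teo}

For polygons, (1) and (2) are the two conjectures mentioned above. Our last result is the duality. The lattice of a chart is replaced by the free group $T_\T$, which is the fundamental group of $\Sigma$ with its marked points identified.

\begin{teo}\label{thm:C}
Let $\Theta$ be the set of monomials that are not a sum of two or more monomials.
\begin{enumerate}
\item The set $\Theta$ is a basis of $\U_S$, invariant under the mapping class group. Its structure constants are non-negative integers.
\item Every cluster monomial belongs to $\Theta$.
\item For every triangulation $\T$, each $\theta\in\Theta$ is a sum of elements of $T_\T$, exactly one of which has maximal degree. Taking this leading term is a bijection $\Theta\to T_\T$.
\end{enumerate}
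\end{teo}

The degree is defined in Section~\ref{sec:lead}. The basis is explicit: its elements are built from paths on $S$ that bounce off the boundary, and these take the place of laminations. We do not treat internal punctures, and we construct the basis only for $n=2$.

The proof of Theorem~\ref{thm:A} follows an idea of C.~Geiss, B.~Leclerc and J.~Schr\"oer \cite{GLS}, who intersect two disjoint clusters in a factorial algebra. Unique factorization is replaced by the theory of torsion modules and universal localizations of P.~M.~Cohn \cite{Cohn} and A.~Schofield \cite{Sch}. The new ingredient is that the matrices expressing general position of flags are pairwise distinct primes in this sense. In Theorem~\ref{thm:C}, our rule for paths that turn back is inspired by the words of W.~Crawley-Boevey \cite{CB}.

\subsection*{Structure of the paper:}
Section~\ref{sec:top} fixes the data attached to the surface. In Section~\ref{sec:reg} we define the algebras of functions in every rank and prove Theorem~\ref{thm:A}. In Section~\ref{sec:two} we identify them in rank two with the algebras of \cite{BR} and deduce Theorem~\ref{thm:B}. Section~\ref{sec:basis} contains the construction of the basis and the proof of Theorem~\ref{thm:C}.

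\section{Topological and combinatorial data}\label{sec:top}

\subsection{Marked surface}
Let $S$ be a compact connected oriented surface with non-empty boundary, and let $P\subset\partial S$ be a finite set that meets every boundary component. We exclude the disks with one or two marked points. The group $\pi=\pi_1(S)$ is free, and it acts freely on the set $\tP$ of lifts of $P$ to the universal covering.

Choose a hyperbolic structure on $S\setminus P$ with geodesic boundary in which the points of $P$ are at infinity. Then $\tP$ is a subset of the circle at infinity, and it inherits a $\pi$-invariant cyclic order. Every $p\in\tP$ has a successor $p^+$ and a predecessor $p^-$. We call $\sigma_p=[p,p^+]$ a \emph{boundary segment}. A \emph{chord} is a pair of distinct points of $\tP$, and two chords \emph{cross} if their four endpoints are distinct and alternate on the circle. The non-trivial homotopy classes of oriented paths between marked points are the $\pi$-orbits of oriented chords.

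A triangulation $\T$ of $S$ with vertex set $P$ lifts to the universal covering, and we use the same letter for the lift. Its edges that are not boundary segments are \emph{internal}. A chord crosses finitely many edges.

\begin{rem}\label{rem:rot}
The map $p\mapsto p^-$ carries $\T$ to a triangulation. If $ab$ is an internal edge of $\T$, then $a^-b^-$ crosses $ab$. So the two triangulations have no common internal edge.
\end{rem}

\subsection{Signs}\label{sec:signs}
Since $\pi$ is free, the holonomy of the hyperbolic structure lifts to $\SL_2(\mathbb R)$. Choose equivariantly a non-zero vector $\eta_p\in\mathbb R^2$ on the line of each $p\in\tP$, and put $s(p,q)=\sgn\det(\eta_p,\eta_q)$. This function is $\pi$-invariant and antisymmetric. It plays the role of the twisting in \cite{KR}, and it allows us to work with untwisted local systems.

\subsection{The dual tree}
The dual tree of $\T$ has a trivalent vertex for each triangle of the universal covering and a leaf for each boundary segment. Let $d(p,q)$ be the distance between the leaves $\sigma_p$ and $\sigma_q$. It is symmetric and $\pi$-invariant.

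\begin{lem}\label{lem:four}
If $pq$ crosses $ab$, then the numbers $d(p,a)+d(b,q)$ and $d(p,b)+d(a,q)$ are distinct, and the larger one equals $d(p,q)+d(a,b)$. The first one is the smaller if an edge of $\T$ separates $\sigma_p,\sigma_a$ from $\sigma_q,\sigma_b$.
\end{lem}

\begin{proof}
In a trivalent tree, four leaves are split into two pairs by some edge. The sum of the distances inside these pairs is strictly smaller than the two other sums, and these are equal. By planarity, the pairs cannot be $\{\sigma_p,\sigma_q\}$ and $\{\sigma_a,\sigma_b\}$.
\end{proof}

\section{Regular functions on decorated local systems}\label{sec:reg}

In this section, $n\geq 2$ is arbitrary. All algebras are unital associative $\Q$-algebras, and modules are right modules unless stated otherwise.

\subsection{Decoration and transversality}\label{sec:loc}
Let $N(A)\subset\GL_n(A)$ be the group of upper unitriangular matrices over an algebra $A$.

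\begin{df}
A \emph{trivialized system} over $A$ consists of a homomorphism $\rho\colon\pi\to\GL_n(A)$ and of matrices $v_p\in\GL_n(A)$, $p\in\tP$, such that $v_{\gamma p}=\rho(\gamma)v_p$. A \emph{decorated $\GL_n(A)$-local system} is a class of trivialized systems for the equivalence
$$(\rho,v_p)\sim(g\rho g^{-1},\,g\,v_p\,n_p),\qquad g\in\GL_n(A),\quad n_p=n_{\gamma p}\in N(A).$$
\end{df}

We write $v_p^1,\dots,v_p^n$ for the columns of $v_p$. The coset $v_pN(A)$ is a flag with a generator of each successive quotient.

\begin{df}
A \emph{pattern} is a subset $\nu\subset\tP\times\{1,\dots,n\}$ with $n$ elements such that $(p,i)\in\nu$ implies $(p,j)\in\nu$ for all $j<i$. Its \emph{support} is its projection to $\tP$. We denote by $V_\nu$ the square matrix with columns $v_p^i$, $(p,i)\in\nu$, taken in any order.

Let $\partial$ be the set of patterns whose support is contained in some $\{p,p^+\}$. A \emph{transversality condition} is a $\pi$-invariant set of patterns $\Sg\supset\partial$. A system is \emph{$\Sg$-transverse} if $V_\nu$ is invertible for all $\nu\in\Sg$.
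\end{df}

Transversality depends only on the equivalence class. We write $\all$ for the set of all patterns, and $\T$ for the set of patterns whose support is contained in a triangle of $\T$. For $n=2$ the latter is the transversality of \cite{KR}.

\begin{lem}\label{lem:normal}
Fix $p_0\in\tP$. A $\partial$-transverse decorated local system has a unique representative such that $v_{p_0}=1$ and every matrix $v_{p^+}^{-1}v_p$ vanishes below the antidiagonal.
\end{lem}

\begin{proof}
Transversality along $\sigma_p$ says that all lower left square blocks of $h=v_{p^+}^{-1}v_p$ are invertible. So there is a unique $n_p\in N(A)$ such that, for each $j$, the last $j-1$ entries of the $j$-th column of $hn_p$ vanish. This shape is preserved by left multiplication by $N(A)$, so $n_p$ does not depend on the representative of $v_{p^+}N(A)$. Finally, $g$ is determined by $v_{p_0}=1$.
\end{proof}

We call this representative \emph{normal}, and we call its matrices $v_p^{-1}v_q$ the \emph{Wilson lines}.

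Let $R'$ be the universal algebra with a homomorphism $\rho\colon\pi\to\GL_n(R')$. Let $R$ be obtained from $R'$ by freely adjoining the set $Z$ of entries of $n\times n$ matrices $v_p$, one for each $\pi$-orbit in $\tP$. The other $v_p$ are defined by equivariance. Let $R_\Sg$ be the universal localization of $R$ at the matrices $V_\nu$, $\nu\in\Sg$. Then $\Hom(R_\Sg,A)$ is the set of $\Sg$-transverse trivialized systems over $A$.

Passing to the normal representative is natural in $A$. It is therefore given by an idempotent endomorphism $\varepsilon$ of $R_\Sg$, which commutes with the maps $R_\Sg\to R_{\Sg'}$ for $\Sg\subset\Sg'$.

\begin{df}
We put $\OO_\Sg=\varepsilon(R_\Sg)$. This algebra represents the functor of $\Sg$-transverse decorated $\GL_n(A)$-local systems.
\end{df}

\begin{rem}
The algebra $\OO_\partial$ is generated by the entries of the Wilson lines. Indeed, in the normal representative $v_p^{\pm1}$ and $\rho(\gamma)$ are Wilson lines. The antidiagonal entries of $v_{p^+}^{-1}v_p$ are invertible, and their inverses are entries of $v_p^{-1}v_{p^+}$. The entries of $V_\nu^{-1}$, $\nu\in\partial$, are polynomials in all these elements.
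\end{rem}

\subsection{Localizations of free ideal rings}\label{sec:fir}
A \emph{fir} is a ring in which all left ideals and all right ideals are free of unique rank. A square matrix of size $m$ is \emph{full} if it is not the product of an $m\times(m-1)$ matrix and an $(m-1)\times m$ matrix. We use the following facts about a fir $R$; see \cite[Sections 2.2, 3.2 and 7.5]{Cohn}.
\begin{itemize}
\item Submodules of free modules are free.
\item The ring $R$ embeds in a skew field $D$, its \emph{universal field of fractions}, over which a square matrix is invertible if and only if it is full.
\item The cokernels of full matrices, called \emph{torsion modules}, are closed under kernels, images, cokernels and extensions. They form an abelian category in which every object has finite length.
\end{itemize}
A full matrix $V$ of size $m$ is an \emph{atom} if its cokernel is a simple object of this category. This means that $VR^m\neq R^m$ and that no submodule of rank $m$ lies strictly between $VR^m$ and $R^m$.

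The first assertion of the next proposition is Cohn's argument for factor-inverting sets. We include it because the second one has a similar proof.

\begin{prop}\label{prop:fir}
Let $R$ be a fir and let $(V_j)_{j\in J}$ be atoms with pairwise non-isomorphic cokernels. For $I\subset J$, let $R_I$ be the universal localization at the $V_j$, $j\in I$. Then $R_I\to D$ is injective, and $R_{I_1}\cap R_{I_2}=R_{I_1\cap I_2}$ in $D$.
\end{prop}

\begin{proof}
Say that a full matrix $C$ has \emph{type $I$} if all composition factors of $\coker C$ are of the form $\coker V_j$, $j\in I$. Then $\coker C\otimes_RR_I$ and $\Tor_1^R(\coker C,R_I)$ vanish, so $C$ is invertible over $R_I$. Every element of $R_I$ has the form $uC^{-1}w$, where $u$ is a row and $w$ is a column over $R$, and $C$ is block triangular with diagonal blocks $1$ or $V_j$, $j\in I$. Such a matrix $C$ has type $I$.

Suppose that $C$ is full and $uC^{-1}w=0$ in $D$. Then $\left(\begin{smallmatrix}C&w\\u&0\end{smallmatrix}\right)$ is singular over $D$, so it is not full. Hence there are square matrices $X,Y$, a row $u'$ and a column $w'$ over $R$ with
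\begin{equation}\label{eq:fact}
C=XY,\qquad w=Xw',\qquad u=u'Y,\qquad u'w'=0.
\end{equation}
The matrices $X$ and $Y$ are full, and their cokernels are a quotient and a subobject of $\coker C$. If $C$ has type $I$, they are therefore invertible over $R_I$, and $uC^{-1}w=u'w'=0$ in $R_I$. This proves injectivity.

Now let $f=u_1C_1^{-1}w_1=u_2C_2^{-1}w_2$ in $D$, where $C_i$ has type $I_i$. Put $M_i=\coker C_i$, and define $\varphi_i\colon M_i\to D/R$ by $\varphi_i(y)=u_iC_i^{-1}y$. Apply \eqref{eq:fact} to $C=C_1\oplus C_2$, $u=(u_1,-u_2)$ and $w=\left(\begin{smallmatrix}w_1\\w_2\end{smallmatrix}\right)$. The columns of $X$ span a torsion submodule $M\cong\coker Y$ of $M_1\oplus M_2$. It contains the class of $w$. Moreover $\varphi_1-\varphi_2$ vanishes on $M$, because $uC^{-1}X=u'$ has entries in $R$.

Let $M'$ be the quotient of the projection of $M$ to $M_1$ by $M\cap M_1$. Then $\varphi_1$ induces a map $M'\to D/R$ whose image contains the class of $f$. We have $M'\cong M/((M\cap M_1)\oplus(M\cap M_2))$, so $M'$ is a subquotient of both $M_1$ and $M_2$. Thus $M'=\coker C'$ with $C'$ of type $I_1\cap I_2$. Every homomorphism $\coker C'\to D/R$ has the form $y\mapsto u''C'^{-1}y$ with $u''$ a row over $R$. Hence $f\in R_{I_1\cap I_2}$.
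\end{proof}

\subsection{Irreducibility of the transversality conditions}
We return to the algebras $R'$ and $R$ of Section~\ref{sec:loc}. They are obtained from $\Q$ and from the free algebra $\Q\langle Z\rangle$ by adjoining finitely many universal automorphisms of the free module of rank $n$. By \cite[Section~5]{Be1}, this operation preserves hereditary algebras and does not change the monoid of finitely generated projective modules. So $R'$ and $R$ are firs. The algebra $\Q\pi$ is a fir as well \cite{Le}. Let $D'$ and $D$ be the universal fields of fractions of $R'$ and $R$.

\begin{lem}\label{lem:rho}
For $0\neq f\in\Q\pi$, the matrix $\rho(f)$ is invertible over $D'$.
\end{lem}

\begin{proof}
The homomorphism $R'\to\Q\pi$ given by $\rho(\gamma)\mapsto\gamma\cdot 1_n$ sends $\rho(f)$ to $f\cdot1_n$, which is invertible over a skew field. So $\rho(f)$ is full.
\end{proof}

\begin{prop}\label{prop:atom}
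For every pattern $\nu$, the matrix $V=V_\nu$ is an atom of $R$.
\end{prop}

\begin{proof}
Grade $R$ by the degree in $Z$, so that $R_0=R'$ and $R_1=R'\otimes\Q Z\otimes R'$. The $j$-th column of $V$ is $\rho(\gamma_j)z_j$, where $z_j$ is a column of variables. The pairs $(\gamma_j,z_j)$ are distinct. As $V$ is homogeneous of degree one, $VR^n\neq R^n$. Let $VR^n\subset I\subset R^n$ with $I$ free of rank $m\leq n$. We show that $m=n$ and that $I$ is $R^n$ or $VR^n$. This proves that $V$ is full and that it is an atom.

Choose a basis $a_1,\dots,a_m$ of $I$ for which $\sum\deg a_j$ is minimal. We claim that the leading forms of the $a_j$ are linearly independent over $R$. They define a graded map $F\to R^n$, where $F$ is free on generators of degrees $\deg a_j$. The image is free, so the kernel is a graded direct summand of $F$. A finitely generated graded projective module $M$ is isomorphic to $(M/MR_{>0})\otimes_{R'}R$, so it has a homogeneous basis. If the kernel were non-zero, $F$ would thus have a homogeneous basis with the same degrees and with one element in the kernel. The corresponding basis of $I$ would have a smaller sum of degrees. This proves the claim.

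Write $V=XY$, where $X$ has columns $a_j$. By the claim, $\deg\sum a_jb_j=\max(\deg a_j+\deg b_j)$ for all $b_j\in R$. Let $X_0$ consist of the $k$ columns of $X$ of degree $0$. Let $X_1$ consist of the leading forms of the $l$ columns of degree $1$, and let $Y_0$ consist of the corresponding rows of $Y$. Then $Y_0$ has entries in $R'$, and taking parts of degree one gives
$$V=X_0Y_1+X_1Y_0,\qquad k+l\leq m\leq n,$$
for some matrix $Y_1$ with entries in $R_1$.

Suppose that $k<n$ and $l<n$. Then there are a non-zero row $\lambda$ and a non-zero column $\mu$ over $D'$ with $\lambda X_0=0$ and $Y_0\mu=0$. So $\lambda V\mu=0$ in $D'\otimes\Q Z\otimes D'$. This means that for every column of variables $z$,
$$\sum_{j:\,z_j=z}\lambda\rho(\gamma_j)\otimes\mu_j=0 .$$
Choose $i$ and a $\Q$-linear form $\psi$ on $D'$ with $\psi(\mu_i)\neq0$. We get $\lambda\rho(f)=0$ for $f=\sum_{z_j=z_i}\psi(\mu_j)\gamma_j\neq0$. This contradicts Lemma~\ref{lem:rho}.

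Suppose that $k=n$, so that $X=X_0$ and $V=X_0Y_1$. In the first column, take the coefficients of the entries of $z_1$, and apply to the last tensor factor a linear form sending $1$ to $1$. This shows that $\rho(\gamma_1)$ is a right multiple of $X_0$. So $X$ is invertible and $I=R^n$.

Suppose that $l=n$, so that $Y=Y_0$ and $V=X_1Y_0$. By Lemma~\ref{lem:rho}, the columns of $V$ are $\Q$-linearly independent elements of $(R')^n\otimes\Q Z$. Applying dual linear forms to the first two tensor factors, we obtain a left inverse of $Y_0$. So $Y$ is invertible and $I=VR^n$.
\end{proof}

\begin{prop}\label{prop:distinct}
If $\nu$ and $\nu'$ lie in different $\pi$-orbits, then $\coker V_\nu$ and $\coker V_{\nu'}$ are not isomorphic.
\end{prop}

\begin{proof}
Choose vectors $\xi(p,i)\in\Q^n$ for $(p,i)\in\tP\times\{1,\dots,n\}$, such that $\nu$ is the only set of $n$ indices whose vectors are dependent. To do so, place the vectors of $\nu$ in general position in a hyperplane, and add the others one at a time in general position. No equivariance is required.

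Let $M$ be the space of functions $\pi\to\Q$, with the action $(\gamma f)(\delta)=f(\delta\gamma)$. It becomes a left $R$-module as follows. The matrix $\rho(\gamma)$ acts on $M^n$ as $\gamma\cdot1_n$. The entries of a column of variables $v_p^i$ act by multiplication by the entries of the function $\delta\mapsto\xi(\delta p,i)$.

After translating each of the $n$ arguments, $V_\nu$ acts on $M^n$ pointwise. At $\delta\in\pi$ it acts by the matrix of the vectors indexed by $\delta\nu$. The same holds for $\nu'$. Hence $\coker V_\nu\otimes_RM\neq0$ and $\coker V_{\nu'}\otimes_RM=0$.
\end{proof}

\subsection{Intersection of the charts}

\begin{teo}\label{thm:int}
For every transversality condition $\Sg$, the algebra $\OO_\Sg$ embeds in $D$. For any two transversality conditions, $\OO_{\Sg_1}\cap\OO_{\Sg_2}=\OO_{\Sg_1\cap\Sg_2}$.
\end{teo}

\begin{proof}
By Propositions~\ref{prop:atom} and~\ref{prop:distinct}, we can apply Proposition~\ref{prop:fir} to the matrices $V_\nu$, one for each orbit of patterns. So all $R_\Sg$ are subalgebras of $R_\all\subset D$, and $R_{\Sg_1}\cap R_{\Sg_2}=R_{\Sg_1\cap\Sg_2}$. The endomorphism $\varepsilon$ of $R_\all$ preserves each $R_\Sg$, and $\OO_\Sg$ is the set of its fixed points in $R_\Sg$.
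\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Two triangulations without a common internal edge have no common triangle, unless $S$ is a triangle. So the intersection of their transversality conditions is $\partial$, and Theorem~\ref{thm:int} applies. Such pairs exist by Remark~\ref{rem:rot}.
\end{proof}

\section{Non-commutative $\mathcal A$-coordinates in rank two}\label{sec:two}

From now on $n=2$.

\subsection{The Berenstein--Retakh algebra}

\begin{df}[\cite{BR}]
The algebra $\A_S$ is generated by invertible elements $x_{pq}=x_{\gamma p,\gamma q}$, for distinct $p,q\in\tP$, subject to the \emph{triangle} and \emph{exchange} relations
\begin{align}
x_{pa}x_{ba}^{-1}x_{bp}&=x_{pb}x_{ab}^{-1}x_{ap}&&\text{for distinct }p,a,b,\label{eq:tri}\\
x_{pq}&=x_{pa}x_{ba}^{-1}x_{bq}+x_{pb}x_{ab}^{-1}x_{aq}&&\text{if $pq$ crosses $ab$.}\label{eq:exch}
\end{align}
The group $T_\T$ is generated by the $x_{pq}$ with $pq$ an edge of $\T$, subject to \eqref{eq:tri} for the triangles of $\T$.
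\end{df}

We use two results of \cite{BR} (see also \cite{BHR}): the group $T_\T$ is free, and the natural map $\Q T_\T\to\A_S$ is injective. The relations of $T_\T$ are the hexagons that tile the covering $\Sigma$ of \cite{KR}.

Put $y_{pq}=s(p,q)x_{pq}$ and $y_{pp}=0$. For $a\neq b$ and arbitrary $p,q$, consider the relation
\begin{equation}\label{eq:signed}
y_{pq}=y_{pa}y_{ba}^{-1}y_{bq}+y_{pb}y_{ab}^{-1}y_{aq}.
\end{equation}
It is trivial if $p$ or $q$ belongs to $\{a,b\}$, and it is \eqref{eq:tri} if $p=q$. The numbers $\det(\eta_p,\eta_q)$ satisfy \eqref{eq:signed}, and their absolute values satisfy Ptolemy's relation. Comparing signs, we see what \eqref{eq:signed} says for four distinct points. The three terms of \eqref{eq:exch} correspond to the pairs of chords $\{pq,ab\}$, $\{pa,bq\}$ and $\{pb,aq\}$, and \emph{the term of the crossing pair is the sum of the two others}.

\begin{lem}\label{lem:signed}
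All relations \eqref{eq:signed} hold in $\A_S$.
\end{lem}

\begin{proof}
Put $\tau^{pq}=y_{pa}^{-1}y_{pq}y_{aq}^{-1}$. The triangle relation says $\tau^{pq}=-\tau^{qp}$. For four distinct points, \eqref{eq:signed} says $\tau^{pb}+\tau^{bq}+\tau^{qp}=0$. This is invariant under permutations of $p,b,q$, and for one of them it is the exchange relation.
\end{proof}

Let $\U$ be the algebra generated by the $x_{pq}$ and by the inverses of $x_{pp^+}$ and $x_{p^+p}$, subject to those relations \eqref{eq:signed} in which $ab$ is a boundary segment. It maps onto $\U_S$. Theorem~\ref{thm:B}(3) is the statement that this map is an isomorphism.

\subsection{Identification of the algebras of functions}
For a decorated local system, let $u_p$ be the second row of $v_p^{-1}$ and put $y_{pq}=u_pv_q^1$. These elements depend only on the equivalence class. Up to the conventions on signs, they are the $\mathcal A$-coordinates of \cite{KR}.

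\begin{prop}\label{prop:ident}
The coordinates $y_{pq}$ identify $\OO_\partial$ with $\U$, $\OO_\all$ with $\A_S$, and $\OO_\T$ with $\Q T_\T$. The last two algebras are the universal localizations of $\U$ at the $x_{pq}$, for all chords and for the edges of $\T$ respectively.
\end{prop}

\begin{proof}
Let $V=(v_a^1,v_b^1)$. The matrix $v_a^{-1}V$ is upper triangular with diagonal entries $1$ and $y_{ab}$. So $V$ is invertible if and only if $y_{ab}$ is, and likewise for $y_{ba}$. In this case the rows of $V^{-1}$ are $y_{ba}^{-1}u_b$ and $y_{ab}^{-1}u_a$, and the identity $VV^{-1}=1$ gives \eqref{eq:signed}. Thus a $\partial$-transverse system over $A$ defines a homomorphism $\U\to A$.

Conversely, let a homomorphism $\U\to A$ be given. Fix a boundary segment $ab$ and put
$$u_p=(y_{pa},\,y_{pb}),\qquad \xi_q=\begin{pmatrix}y_{ba}^{-1}y_{bq}\\y_{ab}^{-1}y_{aq}\end{pmatrix}.$$
Then $u_p\xi_q=y_{pq}$. The columns $\xi_a,\xi_b$ form the standard basis, and $u_a,u_b$ form a basis of rows. Hence relation \eqref{eq:signed} for a boundary segment $cc'$ says that
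$$\xi_cy_{c'c}^{-1}u_{c'}+\xi_{c'}y_{cc'}^{-1}u_c=1.$$
It follows that $(\xi_c,\xi_{c'})$ is invertible, with inverse given by the rows $y_{c'c}^{-1}u_{c'}$ and $y_{cc'}^{-1}u_c$. Put $v_p=(\xi_p,\xi_{p^+}y_{pp^+}^{-1})$ and $\rho(\gamma)=(\xi_{\gamma a},\xi_{\gamma b})$. The invariance of the $y_{pq}$ gives $u_{\gamma p}\rho(\gamma)=u_p$, and then $\rho(\gamma)\xi_q=\xi_{\gamma q}$. So we have a $\partial$-transverse system with the given coordinates. The coset $v_pN(A)$ is determined by $v_p^1$ and $u_p$, so the two constructions are mutually inverse. This proves $\OO_\partial=\U$.

By the first paragraph, $\OO_\Sg$ is obtained from $\U$ by inverting $x_{ab}$ for the chords $ab$ that support a pattern of $\Sg$, and \eqref{eq:signed} holds for these chords. With Lemma~\ref{lem:signed}, this gives $\OO_\all=\A_S$. It also gives a map $\Q T_\T\to\OO_\T$, which is injective because its composition with $\OO_\T\to\A_S$ is.

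If $pq$ is not an edge of $\T$, let $ab$ be the first edge that it crosses. Then $pa$ and $pb$ are edges, while $aq$ and $bq$ cross fewer edges than $pq$. By \eqref{eq:exch} and induction, $x_{pq}$ is a sum of elements of $T_\T$. So the map is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:int}, $\U\subset\Q T_\T\subset\A_S\subset D$. This proves (3). Part (2) follows from Theorem~\ref{thm:A}, and it is trivial for the triangle.

For (1), let $E$ be the universal field of fractions of the fir $\Q T_\T$, which is a free skew field. The algebra $\A_S$ is the localization of $\Q T_\T$ at the non-zero elements $x_{pq}$, so it maps to $E$. Write $f\in\A_S$ as $uC^{-1}w$, with matrices over $\Q T_\T$ and $C$ invertible over $\A_S$. If $f$ vanishes in $E$, then $\left(\begin{smallmatrix}C&w\\u&0\end{smallmatrix}\right)$ is not full over $\Q T_\T$. It is then singular over $D$, so $f$ vanishes in $D$. Hence $f=0$.
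\end{proof}

From now on we identify $\U$ and $\U_S$.

\section{The canonical basis}\label{sec:basis}

We first treat the monomials that are paths, then arbitrary monomials, and finally the leading terms.

\subsection{Itineraries}
Let $\C$ be the $\Q$-linear category with the same generators and relations as $\U$. It has two objects $p^\bullet$ and $p^\circ$ for each $p\in P$, and $x_{pq}$ is a morphism $q^\bullet\to p^\circ$. These objects are the sinks and sources of \cite{KR}. The algebra $\U$ is obtained from $\C$ by identifying all objects.

A monomial $q^\bullet\to p^\circ$ of $\C$, lifted to the universal covering, has the form
\begin{equation}\label{eq:word}
x_{pz_1}\,x_{z_1'z_1}^{-1}\,x_{z_1'z_2}\,x_{z_2'z_2}^{-1}\cdots x_{z_m'z_m}^{-1}\,x_{z_m'q},
\end{equation}
where $z_i$ and $z_i'$ are the endpoints of a boundary segment $e_i$. We call $m$ its \emph{length}. We put $e_0=z_0'=p$ and $e_{m+1}=z_{m+1}=q$, so that $z_i'\neq z_{i+1}$ for all $i$. The \emph{sense} $\epsilon_i$ is $+$ if $z_i'=z_i^+$, and $-$ otherwise. To \emph{reverse} the index $i$ is to exchange $z_i$ and $z_i'$.

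Let $\alpha=z_{i-1}'$ and $\beta=z_{i+1}$. The relations give three moves at the index $i$.
\begin{itemize}
\item[(M1)] If $\alpha=z_i'$ or $\beta=z_i$, two factors cancel, and the monomial equals one of length $m-1$.
\item[(M2)] If $\alpha=\beta$, the monomial equals its reversal at $i$.
\item[(M3)] If $\alpha z_i$ crosses $z_i'\beta$, the monomial is the sum of its reversal at $i$ and of a monomial of length $m-1$.
\end{itemize}
Order the complement of $e_i$ in the circle linearly, in the positive direction. For $\alpha,\beta\notin e_i$, the move (M3) applies exactly when $\epsilon_i=+$ and $\alpha<\beta$, or when $\epsilon_i=-$ and $\alpha>\beta$.

\begin{df}
An \emph{itinerary} is a sequence $w=(p,e_1,\dots,e_m,q)$, with $m\geq0$, points $p,q\in\tP$ and boundary segments $e_i$, in which consecutive terms are disjoint. An index $1\leq i\leq m$ is a \emph{U-turn} if $e_{i-1}=e_{i+1}$. At any other index, the \emph{natural sense} is $+$ if $e_{i-1}>e_{i+1}$ and $-$ otherwise. Here segments are compared by their midpoints.
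\end{df}

An itinerary together with any choice of senses defines a monomial \eqref{eq:word}. The itineraries $(p,e_1,p)$ are exceptional: by (M2) both senses give the same element, which we denote by $\theta_w$. In every other itinerary the U-turns satisfy $2\leq i\leq m-1$. At such a U-turn, $\alpha$ and $\beta$ are endpoints of the same segment, and we read off the following rule:
\begin{equation}\label{eq:uturn}
\text{(M2) applies if }\epsilon_{i-1}\neq\epsilon_{i+1},\qquad\text{(M3) applies if }\epsilon_{i-1}=\epsilon_{i+1}\neq\epsilon_i.
\end{equation}

\begin{df}
A choice of senses is \emph{taut} if the sense is natural at every index that is not a U-turn, and if for every maximal interval $[i,j]$ of U-turns the sequence $\epsilon_{i-1},\dots,\epsilon_{j+1}$ changes sign at most once. We denote by $\theta_w$ the monomial of a taut choice.
\end{df}

Taut choices exist, and they differ only in the positions of the changes of sign. By \eqref{eq:uturn}, such a change can be shifted by (M2). So $\theta_w$ is well defined, and it depends only on the $\pi$-orbit of $w$.

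\subsection{Straightening}

\begin{prop}\label{prop:span}
Every monomial \eqref{eq:word} is a non-empty sum of elements $\theta_w$.
\end{prop}

\begin{proof}
We use induction on $m$. The case $m=0$ is clear.

Suppose first that $e_i$ meets $e_{i+1}$ for some $i$. If $i=0$, then $p=z_1'$ and (M1) applies. The case $i=m$ is symmetric, so let $0<i<m$. If $z_{i+1}\in e_i$ or $z_i'\in e_{i+1}$, then (M1) applies at $i$ or at $i+1$. Otherwise $z_i=z_{i+1}'$, and $z_i',z_i,z_{i+1}$ are three consecutive points. At the index $i$, either $\alpha=z_i'$, or $\alpha=z_{i+1}=\beta$, or $\alpha z_i$ crosses $z_i'z_{i+1}$. So one of the three moves applies. In the last two cases, (M1) applies to the reversed monomial at $i+1$. In all cases we obtain a non-empty sum of shorter monomials.

Suppose now that $w=(e_0,\dots,e_{m+1})$ is an itinerary, which we may assume is not exceptional. Let $i$ be an index that is not a U-turn. If $e_{i-1}>e_{i+1}$, then $\alpha\geq\beta$ whatever the other senses are, and symmetrically in the opposite case. So if the sense at $i$ is not natural, (M2) or (M3) makes it natural. We do this at all such indices.

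If the senses are still not taut, there are consecutive U-turns $i,\dots,j$ with
$$\epsilon_i=\dots=\epsilon_j\neq\epsilon_{i-1}=\epsilon_{j+1}.$$
By \eqref{eq:uturn}, we can reverse $i,\dots,j-1$ successively by (M2), and then $j$ by (M3). This removes two changes of sign. Repeating the process, we write our monomial as $\theta_w$ plus a sum of shorter monomials.
\end{proof}

\subsection{Linear independence}

\begin{prop}\label{prop:indep}
The elements $\theta_w$, for $w$ running through the $\pi$-orbits of itineraries with given endpoints in $P$, are linearly independent in $\C$.
\end{prop}

\begin{proof}
Fix a lift $q\in\tP$ of the last endpoint. Let $\V$ be the vector space whose basis consists of the sequences $t=(e_1,\dots,e_m,q)$, $m\geq0$, in which consecutive terms are disjoint. It is filtered by the length $m$. We call the first term of $t$ its \emph{head}. If a segment $e$ is disjoint from the head of $t$, we write $et$ for the concatenation.

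For $p\in\tP$, let $L_p\subset\V$ be spanned by all vectors
$$\sigma_pt,\qquad t-\sigma_{p^-}t,\qquad\text{and }(q)\text{ if }p=q.$$
The longest terms of these vectors are, up to sign, exactly the sequences whose head contains $p$, each occurring once. So the sequences whose head does not contain $p$ form a basis of $\V/L_p$, compatible with the filtration.

Let $b=a^+$ and $e=\sigma_a$. We claim that $L_a\to\V/L_b$ is bijective. The vector $et$ maps to $t$, and this accounts for the sequences whose head contains neither $a$ nor $b$. The other basis vectors of $\V/L_b$ have the form $\sigma_{a^-}t$, or $(q)$ if $q=a$. Up to sign and shorter terms, they are the images of $t-\sigma_{a^-}t$ and of $(q)$. The map is thus triangular, and the claim follows.

Hence $\V=L_a\oplus L_b$. The projection $\Pi_e$ onto $L_a$ raises the length by at most one, and $\Pi_et=et$ whenever $et$ is defined.

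We now define a representation of $\C$. Send $p^\bullet$ to $\bigoplus L_{\tilde p}$ and $p^\circ$ to $\bigoplus\V/L_{\tilde p}$, where $\tilde p$ runs through the lifts of $p$. Let $y_{ab}$ act by the natural maps $L_{\gamma b}\to\V/L_{\gamma a}$, $\gamma\in\pi$. The boundary arcs act invertibly, and \eqref{eq:signed} for the segment $e$ is the identity $1=\Pi_e+(1-\Pi_e)$.

For $w=(p,e_1,\dots,e_m,q)$, the element $\theta_w$ acts on $(q)\in L_q$ as a product of operators $\pm\Pi_{e_i}$ or $\pm(1-\Pi_{e_i})$, followed by the projection to $\V/L_p$. The result is $\pm(e_1,\dots,e_m,q)$ plus shorter terms. These vectors are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}, parts (1) and (2)]
By the proof of Proposition~\ref{prop:ident}, every monomial is a non-empty sum of elements of $T_\T$, for every $\T$. A cluster monomial is a single element of some $T_\T$, so it is not a sum of two or more monomials. This proves (2).

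Every object of $\C$ is isomorphic, through a boundary arc, to an object of the other kind. So Propositions~\ref{prop:span} and~\ref{prop:indep} provide each morphism space of $\C$ with a basis of monomials, such that every monomial is a non-empty sum of basis elements. The identities belong to these bases, because they are cluster monomials.

The algebra $\U$ is generated by the basis elements other than identities. Its relations are the rules $cc'\to(\text{expansion of }cc'\text{ in }\C)$ for composable pairs, with identities replaced by $1$. These rules shorten words, and their overlaps are resolved by associativity in $\C$. By the diamond lemma \cite{Be2}, the words with no composable pair of adjacent letters form a basis $B$ of $\U$. The rules have non-negative integer coefficients, so every monomial is a non-empty sum of elements of $B$.

By linear independence, an element of $B$ is not a sum of two or more monomials, while every other monomial is. Thus $B=\Theta$. A product of two elements of $\Theta$ is a monomial, so the structure constants are non-negative integers. The mapping class group permutes the monomials, so it preserves $\Theta$.
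\end{proof}

\subsection{Leading terms}\label{sec:lead}
Fix a triangulation $\T$. Since $d$ is symmetric, there is a homomorphism $\deg\colon T_\T\to\mathbb Z$ with $\deg x_{ab}=d(a,b)$ for all edges $ab$.

\begin{lem}\label{lem:lead}
In the expansion of a monomial in $\Q T_\T$, exactly one term has maximal degree, and its coefficient is $1$. This leading term is multiplicative, and for $x_{pq}$ it has degree $d(p,q)$.
\end{lem}

\begin{proof}
For $x_{pq}$, use the induction at the end of the proof of Proposition~\ref{prop:ident}. By Lemma~\ref{lem:four}, the leading terms of the two summands in \eqref{eq:exch} have different degrees, and the larger one is $d(p,q)$. The statement for products follows.
\end{proof}

The degree of a monomial is by definition that of its leading term.

\begin{lem}\label{lem:inv}
For every edge $ab$ of $\T$ there are monomials $m_1,m_2$ of degree $-d(a,b)$ such that each of $x_{ab}m_1-1$ and $m_2x_{ab}-1$ is zero or a monomial of negative degree.
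\end{lem}

\begin{proof}
This is clear for boundary segments. If $ab$ is internal, it crosses $a^-b^-$, and \eqref{eq:signed} for the segment $b^-b$ gives
$$x_{ab}\cdot x_{b^-b}^{-1}\,x_{b^-a^-}\,x_{aa^-}^{-1}=1+x_{ab^-}\,x_{bb^-}^{-1}\,x_{ba^-}\,x_{aa^-}^{-1}.$$
The edge $ab$ separates $\sigma_a,\sigma_{b^-}$ from $\sigma_b,\sigma_{a^-}$. By Lemma~\ref{lem:four},
$$d(a,b^-)+d(b,a^-)<d(a,a^-)+d(b,b^-)=d(a,b)+d(a^-,b^-).$$
This gives $m_1$. To obtain $m_2$, take the same identity for $x_{ba}$ and apply the anti-automorphism $x_{pq}\mapsto x_{qp}$, which preserves degrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}, part (3)]
The first assertion is Lemma~\ref{lem:lead}. By Lemma~\ref{lem:inv}, the leading terms of monomials include $x_{ab}^{\pm1}$ for all edges $ab$. By multiplicativity, they exhaust $T_\T$. Write a monomial as a sum of elements of $\Theta$. There is no cancellation in $\Q T_\T$, so the degrees of the summands are at most the degree of the monomial, and one summand has the same leading term. Hence $\Theta\to T_\T$ is surjective.

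Let $F_k\subset\U$ be the span of the elements of $\Theta$ of degree at most $k$. We have just seen that it contains all monomials of degree at most $k$. So $F_kF_l\subset F_{k+l}$. Let $\hat\U=\varprojlim\U/F_{-k}$ be the completed algebra, and let $\hat F_k$ be the closure of $F_k$. Since $\Theta$ is a basis, $\U$ embeds in $\hat\U$, and $\U\cap\hat F_k=F_k$.

By Lemma~\ref{lem:inv} and the geometric series, every edge $x_{ab}$ is invertible in $\hat\U$, with inverse in $\hat F_{-d(a,b)}$. By Proposition~\ref{prop:ident}, the inclusion $\U\subset\hat\U$ extends to a homomorphism $\Q T_\T\to\hat\U$. It sends every element of $T_\T$ of degree $k$ into $\hat F_k$.

Let $\theta,\theta'\in\Theta$ have the same leading term, of degree $k$. Then $\theta-\theta'$ is a combination of elements of $T_\T$ of degree less than $k$, so it lies in $\U\cap\hat F_{k-1}=F_{k-1}$. As $\Theta$ is a basis, this forces $\theta=\theta'$.
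\end{proof}

\begin{rem}
For any two triangulations, Theorem~\ref{thm:C} gives a bijection $T_{\T_1}\to\Theta\to T_{\T_2}$, and these bijections compose transitively. They are the non-commutative counterparts of the piecewise linear changes of coordinates on the space of laminations in \cite{FG}.
\end{rem}

\end{document}
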